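\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\vol}{\operatorname{vol}}

\title{Higher moments of the Siegel transform and lattice points in convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, up to constants, the $L^p$-norm of the centered Siegel transform of an arbitrary function on $\R^n$, for all $p\geq2$ up to the largest even integer below $n/2$. The answer involves the function and its Fourier transform symmetrically. As an application we show that for every convex body, with no assumption on its boundary, and for almost every lattice, the error in counting lattice points in the dilate by $t$ is $O(t^{(n-1)/2+O(1/n)})$. Schmidt's theorem gives the exponent $n/2$, and for a ball no exponent below $(n-1)/2$ is possible.
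\end{abstract}
\maketitle

\section*{Introduction}
Let $X_n$ be the space of unimodular lattices in $\R^n$, $n\geq3$, with its invariant probability measure $\nu_n$. The Siegel transform of an integrable function $f$, and its centered version, are
$$F_f(\Lambda)=\sum_{v\in\Lambda\setminus\{0\}}f(v),\qquad E_f(\Lambda)=F_f(\Lambda)-\int_{\R^n}f(x)dx.$$
Siegel \cite{Siegel} proved that $E_f$ has mean zero. The second moment formula of Rogers \cite{Rogers} implies that $\|E_f\|_2\ll\|f\|_2$, so $E_f$ is defined by continuity for every $f\in L^2(\R^n)$. This inequality requires no regularity of $f$, and most applications rest on it. In particular, it is the main input in Schmidt's counting theorem \cite{Schmidt60}, which gives, for a star shaped set $B$ and $\nu_n$-a.e. $\Lambda$,
\begin{equation}\label{e:Schmidt}
\#(\Lambda\cap tB)=t^n\vol(B)+O(t^{n/2}\log^2t).
\end{equation}
Kelmer and Yu \cite{KY} established the same inequality for symplectic lattices, and deduced \eqref{e:Schmidt} for these as well.

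The exponent $n/2$ is not believed to be the true one. For a ball, Landau showed that the remainder is never $o(t^{(n-1)/2})$, and G\"otze conjectured that it is $O(t^{(n-1)/2+\epsilon})$ for almost every lattice (see \cite{Gotze,Holmin,Kelmer}).

\begin{rem}
For balls, Holmin \cite{Holmin} (when $n=2,3$) and Kelmer \cite{Kelmer} obtained the conjectured exponent in mean square over compact sets of lattices. Such bounds control sparse sequences of radii, but not all radii at once. For polytopes the generic remainder is much smaller, by work of Skriganov \cite{Skriganov}.
\end{rem}

To go below $n/2$ it is natural to use higher moments. Rogers gave a formula for every moment of order less than $n$, as an infinite sum of integrals, and Schmidt \cite{Schmidt58} proved that it converges for bounded compactly supported functions (see \cite{Pfitscher} for integrability questions on other groups). But for oscillating $f$ these integrals have a great deal of cancellation, and the size of the moment is not apparent from the formula. Our first result determines this size. Let
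$$p_n=2\left\lfloor\tfrac{n-1}{4}\right\rfloor$$
be the largest even integer smaller than $n/2$, and let $\hat f$ be the Fourier transform of $f$.

\begin{thm}\label{t:moments}
Let $n\geq9$ and let $2\leq p\leq p_n$ be real. For every even $f\in L^2(\R^n)$,
$$\|E_f\|_p\asymp\|f\|_2+\|f\|_p+\|\hat f\|_p,$$
with constants depending only on $n$. The upper bound holds for every $f\in L^2(\R^n)$.
\end{thm}

\begin{rem}
Since $E_f$ depends only on the even part of $f$, this covers all functions. If the lattice is replaced by a Poisson process, the norm is comparable to $\|f\|_2+\|f\|_p$ by Rosenthal's inequality \cite{Rosenthal}. The extra term reflects Poisson summation, and the theorem says that no other feature of lattices affects the order of these moments. Some restriction on $p$ is necessary. For a Gaussian $f$ and $p\geq n$ the left side is infinite, because the lattices with a nonzero vector shorter than $\epsilon$ have measure $\gg\epsilon^n$.
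\end{rem}

Behind Theorem \ref{t:moments} is a more precise statement, which attributes the large values of $E_f$ to individual vectors of $\Lambda$ and of the dual lattice $\Lambda^*$.

\begin{thm}\label{t:structure}
Let $n\geq9$. For any nonzero $f\in L^2(\R^n)$ and any $\lambda\geq\|f\|_2$,
$$E_f(\Lambda)=\sum_{\substack{v\in\Lambda\setminus\{0\}\\|f(v)|>\lambda}}f(v)+\sum_{\substack{\xi\in\Lambda^*\setminus\{0\}\\|\hat f(\xi)|>\lambda}}\hat f(\xi)+\cE(\Lambda),\qquad\text{where }\ \|\cE\|_{p_n}\ll_n\lambda.$$
\end{thm}

We turn to lattice point counting. For a Borel set $B$ with indicator function $\chi_B$, write $D(\Lambda,B)=\big|\frac{\#(\Lambda\cap B)}{\vol(B)}-1\big|$ for the discrepancy.

\begin{cor}\label{c:Borel}
Let $n\geq9$ and $2\leq p\leq p_n$. If $B\subseteq\R^n\setminus\{0\}$ is Borel and $1\leq\vol(B)<\infty$, then
$$\int_{X_n}D(\Lambda,B)^pd\nu_n(\Lambda)\ll_n\frac{1}{\vol(B)^{p/2}}+\frac{\|\hat\chi_B\|_p^p}{\vol(B)^p}.$$
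When $B=-B$ the two sides are comparable.
\end{cor}

The right side also bounds the measure of the set of lattices that miss $B$. For $p=2$ this is the random Minkowski theorem of Athreya and Margulis \cite{AM}.

When $B$ is a ball, the second term has order $1/\vol(B)$ for every $p$. So the higher moments of the discrepancy, used directly, do not improve \eqref{e:Schmidt}. Theorem \ref{t:structure} lets us discard the lattices responsible for this term, and leads to our main application.

\begin{thm}\label{t:convex}
Let $n\geq9$, let $B\subseteq\R^n$ be any compact convex set with nonempty interior, and let $x_0\in\R^n$. For $\nu_n$-a.e. $\Lambda\in X_n$, for every $\epsilon>0$ and all $t\geq1$,
$$\#(\Lambda\cap(tB+x_0))=t^n\vol(B)+O\big(t^{\frac{n-1}{2}+\frac1{p_n}+\epsilon}\big),$$
where the constant depends on $\Lambda,B,x_0$ and $\epsilon$. When $x_0=0$ the same estimate holds for primitive vectors, with main term $t^n\vol(B)/\zeta(n)$.
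\end{thm}

Since $1/p_n\leq\min\{\frac14,\frac2{n-4}\}$, this saves a power of $t$ over \eqref{e:Schmidt} in every dimension $n\geq9$. By Landau's result, the exponent is within $\frac2{n-4}$ of the best one that can hold for all convex bodies.

\begin{rem}
We do not prove G\"otze's conjecture, which would require removing the term $1/p_n$ for balls. We also leave open whether Theorem \ref{t:moments} holds for $p_n<p<n$, and whether it holds for symplectic lattices. In the symplectic case the Fourier transform is already visible in the second moment, as shown by Holm and Kim \cite{HK}.
\end{rem}

The main new step is Lemma \ref{l:key}. The terms in Rogers' formula are indexed by rational subspaces. We write each term as an inner product of two functions, and estimate one of them directly and the other through its Fourier transform. The resulting bound involves no $L^1$-norm, and it decays with the height of the subspace quickly enough to be summed. For Theorem \ref{t:convex} we combine this with a maximal estimate for $\hat\chi_B$ and with the dyadic argument of \cite{Schmidt60}.

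\section{Preliminaries and notation}
\subsection{Notations}
We put $e(x)=e^{2\pi ix}$ and $\hat f(\xi)=\int f(x)e(-x\cdot\xi)dx$. Norms on $X_n$ are taken with respect to $\nu_n$. The Euclidean norm is $|x|$, the maximum norm is $|x|_\infty$, and $\D$ is the closed unit ball of $\R^n$. If $A$ is a $k\times r$ matrix and $x=(x_1,\ldots,x_r)\in(\R^n)^r$, then $Ax\in(\R^n)^k$ has components $(Ax)_i=\sum_jA_{ij}x_j$. Implied constants may always depend on $n$.

\subsection{Rational subspaces}\label{s:subspaces}
For an integer $1\leq p<n$, let $\cV_p$ be the set of subspaces of $\Q^p$ that lie in no coordinate hyperplane. Given $V\in\cV_p$ of dimension $r$, let $A$ be a $p\times r$ matrix whose columns are a basis of $V\cap\Z^p$. The height $H=H(V)$ is the largest absolute value of an $r\times r$ minor of $A$.

Choose a set $I$ of $r$ rows with $|\det A_I|=H$. The rows of $AA_I^{-1}$ indexed by $I$ form an identity matrix. Its other rows $m_j$, $j\notin I$, form a $(p-r)\times r$ matrix $M$, and $V$ is determined by $I$ and $M$. Every minor of $M$ is $\pm H^{-1}$ times a maximal minor of $A$. Hence
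\begin{equation}\label{e:minors}
\text{every nonzero minor of $M$ has absolute value in $[H^{-1},1]$.}
\end{equation}
No $m_j$ is zero, because $V\in\cV_p$. The rows of $A$ generate $\Z^r$, so the $m_j$ together with $\Z^r$ generate the lattice $\cL=\Z^rA_I^{-1}$, which contains $\Z^r$ with index $H$.

By duality and Hermite normal form, the number of lattices containing $\Z^r$ with index at most $T$ is
\begin{equation}\label{e:superlattices}
\sum_{d_1\cdots d_r\leq T}d_2d_3^2\cdots d_r^{r-1}\ll T^r.
\end{equation}
For a given $\cL$ there are at most $3^rH$ choices of each $m_j$. This recovers Schmidt's bound \cite{Schmidt67}
\begin{equation}\label{e:count}
\#\{V\in\cV_p:H(V)\leq T\}\ll T^p.
\end{equation}

\subsection{Rogers' formula}
With the notation above, set
\begin{equation}\label{e:IV}
\begin{split}
J_V(f_1,\ldots,f_p)&=\int_{(\R^n)^r}\prod_{i=1}^pf_i((Ax)_i)dx\\
&=H^{-n}\int_{(\R^n)^I}\prod_{i\in I}f_i(x_i)\prod_{j\notin I}f_j((Mx)_j)dx.
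\end{split}
\end{equation}
Rogers' formula \cite[Theorem 4]{Rogers} can be stated as follows. For $p<n$ and nonnegative Borel functions $f_i$,
\begin{equation}\label{e:Rogers}
\int_{X_n}F_{f_1}\cdots F_{f_p}\,d\nu_n=\sum_{V\in\cV_p}J_V(f_1,\ldots,f_p).
\end{equation}
To confirm this normalization, note that each $p$-tuple of nonzero vectors of $\Lambda$ equals $Ax$ for a unique $V$ and a unique linearly independent tuple $x\in\Lambda^r$. For $r<n$, the mean of a sum over independent $r$-tuples is the Lebesgue integral. The identity extends to complex $f_i$ whenever it is finite for the $|f_i|$.

Taking $p=2$ gives, for $f,g\in L^1\cap L^2$,
\begin{equation}\label{e:cov}
\langle E_f,E_g\rangle=\langle\cT f,g\rangle,\qquad\cT f(x)=\frac1{\zeta(n)}\sum_{a\neq0}\sum_{b\geq1}b^{-n}f(ax/b).
\end{equation}
If $p'$ is the exponent conjugate to $p$, then
\begin{equation}\label{e:dilate}
\|b^{-n}f(a\,\cdot/b)\|_p=|a|^{-n/p}b^{-n/p'}\|f\|_p.
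\end{equation}
So $\cT$ is bounded on $L^2$, and both the map $f\mapsto E_f$ and the identity \eqref{e:cov} extend to $L^2(\R^n)$.

\subsection{Duality}
The involution $\Lambda\mapsto\Lambda^*$ preserves $\nu_n$. For Schwartz $f$, Poisson summation reads $F_f(\Lambda)+f(0)=F_{\hat f}(\Lambda^*)+\hat f(0)$, that is,
\begin{equation}\label{e:dual}
E_f(\Lambda)=E_{\hat f}(\Lambda^*).
\end{equation}
By continuity, this holds almost everywhere for every $f\in L^2(\R^n)$.

\section{Estimates for Rogers' integrals}
We bound the sum in \eqref{e:Rogers} in two situations. The first estimate ignores cancellation, and will be applied to functions with small support. The second handles functions that are bounded together with their Fourier transforms.

\subsection{Integrable functions}
\begin{Prop}\label{p:positive}
For an integer $1\leq p<n$ and a Borel function $g\geq0$, we have $\|F_g\|_p\ll\|g\|_1+\|g\|_p$.
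\end{Prop}
\begin{proof}
We may assume that $\|g\|_q\leq1$ for all $1\leq q\leq p$. Fix $V\in\cV_p$. For each $j\notin I$, choose a coordinate $i(j)\in I$ at which $m_j$ is largest in absolute value, and let $I_j=(I\setminus\{i(j)\})\cup\{j\}$. Then $|\det A_{I_j}|=H|m_j|_\infty$.

Give $I$ the weight $w_I=r/p$ and each $I_j$ the weight $w_{I_j}=1/p$. These weights sum to one. The total weight $\theta_i$ of the sets containing $i$ lies in $[1/p,1]$. With $K$ running over these sets, H\"older's inequality gives
$$J_V(g,\ldots,g)\leq\prod_K\Big(\int\prod_{i\in K}g((Ax)_i)^{1/\theta_i}dx\Big)^{w_K}\leq H^{-nr/p}\prod_{j\notin I}(H|m_j|_\infty)^{-n/p}.$$

Now fix $I$ and $\cL$. We claim that, for $\rho\leq1$, the set $P$ of nonzero $m\in\cL$ with $|m|_\infty\leq\rho$ has at most $9^rH\rho$ elements. Suppose $P$ is nonempty, and let $m_0\in P$ have maximal norm $\rho_0$. The translates $P+3km_0$, for integers $0\leq k\leq1/\rho_0$, are disjoint subsets of $\cL\cap[-4,4]^r$. This set has at most $9^rH$ elements, which proves the claim.

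Nonzero vectors of $\cL$ have norm at least $1/H$, and $n/p>1$. A dyadic decomposition therefore gives
$$\sum_{m\in\cL,\ 0<|m|_\infty\leq1}(H|m|_\infty)^{-n/p}\ll1.$$
So the subspaces with given $I$ and $\cL$ contribute $O(H^{-nr/p})$ to \eqref{e:Rogers}. The sum over $\cL$ converges by \eqref{e:superlattices}, since $nr/p>r$.
\end{proof}

In particular, \eqref{e:Rogers} holds for all Schwartz functions.

\subsection{Functions with bounded Fourier transform}
Put
$$N(f)=\max\{\|f\|_2,\|f\|_\infty,\|\hat f\|_\infty\}.$$

\begin{Lem}\label{l:key}
If $f_1,\ldots,f_p$ are Schwartz functions with $N(f_i)\leq1$, then for every $V\in\cV_p$,
$$|J_V(f_1,\ldots,f_p)|\leq H(V)^{-n/2}.$$
\end{Lem}
\begin{proof}
If $V=\Q^p$, then $H=1$ and $J_V=\prod_i\hat f_i(0)$. Otherwise $M$ has rank $s\geq1$. Choose a nonsingular $s\times s$ submatrix $M_0$, with row set $R\subseteq I^c$ and column set $S\subseteq I$. We can factor
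$$M=CM_0Q,$$
where the rows of $C$ indexed by $R$ form an identity matrix, and so do the columns of $Q$ indexed by $S$.

Define two functions on $(\R^n)^s$. Let $\Psi(y)=\prod_{j\notin I}f_j((Cy)_j)$, and let $\Phi$ be the density of the image of the measure $\prod_{i\in I}f_i(x_i)dx$ under the surjection $x\mapsto Qx$. Then \eqref{e:IV} becomes
$$J_V=H^{-n}\int_{(\R^n)^s}\Phi(y)\Psi(M_0y)dy.$$

The factors of $\Psi$ with $j\in R$ depend on distinct coordinates of $y$, and its other factors are bounded by one. Hence $\|\Psi\|_2\leq\prod_{j\in R}\|f_j\|_2\leq1$. The Fourier transform of $\Phi$ has the same form, namely
$$\hat\Phi(\eta)=\prod_{i\in I}\hat f_i((Q^t\eta)_i).$$
The same reasoning gives $\|\hat\Phi\|_2\leq\prod_{i\in S}\|\hat f_i\|_2\leq1$, so $\|\Phi\|_2\leq1$. By Cauchy--Schwarz and \eqref{e:minors},
\[|J_V|\leq H^{-n}|\det M_0|^{-n/2}\leq H^{-n/2}.\qedhere\]
\end{proof}

\begin{Prop}\label{p:bounded}
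For $n\geq9$ and every $f\in L^2(\R^n)$, we have $\|E_f\|_{p_n}\ll N(f)$.
\end{Prop}
\begin{proof}
Let $p=p_n$ and assume that $N(f)=1$. If $f$ is Schwartz, apply \eqref{e:Rogers} with half of the $f_i$ equal to $f$ and the rest equal to $\bar f$. By Lemma \ref{l:key},
$$\|F_f\|_p^p\leq\sum_{V\in\cV_p}H(V)^{-n/2}.$$
This is finite by \eqref{e:count}, because $p<n/2$. Since $|\int f|=|\hat f(0)|\leq1$, we get $\|E_f\|_p\ll1$.

In general, let $\gamma_k(x)=e^{-\pi|x|^2/k}$ and $g_k=(f\gamma_k)*\hat\gamma_k$. These are Schwartz functions, with $\hat g_k=(\hat f*\hat\gamma_k)\gamma_k$. Thus $N(g_k)\leq1$, and $g_k\to f$ in $L^2$. A subsequence of $E_{g_k}$ converges to $E_f$ almost everywhere, and Fatou's lemma finishes the proof.
\end{proof}

\section{Proof of the moment bounds}
\subsection{Proof of Theorem \ref{t:structure}}
The point is that removing the large values of a function changes its Fourier transform by a bounded amount. Define $f_1$, $f_2$ and $f_0$ by
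$$f_1=f\chi_{\{|f|>\lambda\}},\qquad\hat f_2=\hat f\chi_{\{|\hat f|>\lambda\}},\qquad f_0=f-f_1-f_2.$$
Both $\|f_1\|_1$ and $\|\hat f_2\|_1$ are at most $\|f\|_2^2/\lambda\leq\lambda$. Therefore
$$\|f_0\|_\infty\leq\|f-f_1\|_\infty+\|\hat f_2\|_1\leq2\lambda,\qquad\|\hat f_0\|_\infty\leq\|\hat f-\hat f_2\|_\infty+\|f_1\|_1\leq2\lambda.$$
Also $\|f_0\|_2\leq2\lambda$, so $\|E_{f_0}\|_{p_n}\ll\lambda$ by Proposition \ref{p:bounded}. Applying \eqref{e:dual} to $f_2$, we obtain
$$E_f(\Lambda)=F_{f_1}(\Lambda)+F_{\hat f_2}(\Lambda^*)+\Big(E_{f_0}(\Lambda)-\int f_1-\int\hat f_2\Big).$$
The expression in parentheses has $L^{p_n}$-norm $O(\lambda)$. \qed

\subsection{The upper bound in Theorem \ref{t:moments}}
Let $S\subseteq\R^n$ have volume at most one. The map $g\mapsto F_g$ is bounded from $L^q(S)$ to $L^q(X_n)$ for $q=1$ and for $q=p_n$, uniformly in $S$, by Proposition \ref{p:positive}. By the Riesz--Thorin theorem the same is true for $q=p$.

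Apply Theorem \ref{t:structure} with $\lambda=\|f\|_2$. The sets $\{|f|>\lambda\}$ and $\{|\hat f|>\lambda\}$ have volume at most one. So the three terms in that theorem have $L^p$-norms $O(\|f\|_p)$, $O(\|\hat f\|_p)$ and $O(\|f\|_2)$. \qed

\subsection{The lower bound in Theorem \ref{t:moments}}
Let $f$ be even, with $\|E_f\|_p<\infty$. For $g\in L^1\cap L^2$ we have $\|E_g\|_1\leq2\|g\|_1$ and $\|E_g\|_2\ll\|g\|_2$. Interpolation gives $\|E_g\|_{p'}\ll\|g\|_{p'}$. By \eqref{e:cov},
$$|\langle\cT f,g\rangle|\ll\|E_f\|_p\|g\|_{p'},$$
and hence $\|\cT f\|_p\ll\|E_f\|_p$. Since $f$ is even, M\"obius inversion in $a$ and in $b$ gives
$$f(x)=\frac{\zeta(n)}2\sum_{a,b\geq1}\mu(a)\mu(b)b^{-n}(\cT f)(ax/b).$$
By \eqref{e:dilate} this series converges absolutely in $L^2$ and in $L^p$, and $\|f\|_p\ll\|\cT f\|_p\ll\|E_f\|_p$. The case $p=2$ gives $\|f\|_2\ll\|E_f\|_2\leq\|E_f\|_p$. Finally, the same bound applied to $\hat f$, together with \eqref{e:dual}, gives $\|\hat f\|_p\ll\|E_f\|_p$. \qed

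\section{The Fourier transform of a convex body}
To use Theorem \ref{t:structure} for all dilates of $B$ at once, we need to control $\hat\chi_B$ along rays. For $R\geq1$ and $\omega\in S^{n-1}$, let
$$\cM_R(\omega)=\sup_{R\leq r\leq2R}\big(|\hat\chi_B(r\omega)|+|\partial_r\hat\chi_B(r\omega)|\big).$$

\begin{Prop}\label{p:maximal}
For every convex body $B$ and every $0<s<\frac{n+1}2$, we have $\|\cM_R\|_{L^2(S^{n-1})}\ll_{B,s}R^{-s}$.
\end{Prop}

\begin{rem}
For a single radius $r$, the sharp decay of the spherical mean square of $\hat\chi_B$ is due to Brandolini, Hofmann and Iosevich \cite{BHI}. Maximal estimates under smoothness assumptions go back to Randol \cite{Randol} and Svensson \cite{Svensson}. We prove only the form that we need, and make no attempt to reach the endpoint. As in \cite{BCT}, we work with finite differences of the section function. The covering argument is adapted from Ewald, Larman and Rogers \cite{ELR}.
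\end{rem}

For a convex body $K$, let $A_K(\omega,\tau)$ be the $(n-1)$-dimensional volume of $K\cap\{x\cdot\omega=\tau\}$. Its Fourier transform in $\tau$ is $r\mapsto\hat\chi_K(r\omega)$. We write $H^s$ for the $L^2$ Sobolev spaces. Throughout this section $0<s<\frac{n+1}2$ is fixed.

\subsection{Sections near the center}
Fix $\psi\in C_c^\infty(-\frac14,\frac14)$ with $\psi=1$ on $[-\frac15,\frac15]$.

\begin{Lem}\label{l:local}
If $K$ is a convex body with $\D\subseteq K\subseteq C\D$, then
$$\int_{S^{n-1}}\|\psi A_K(\omega,\cdot)\|_{H^s(\R)}^2d\omega\ll_{C,s}1.$$
\end{Lem}
\begin{proof}
We first consider hyperplanes through a fixed point $z$ with $|z|\leq\frac12$. Let $\rho$ be the gauge function of $K-z$. It is convex and $2$-Lipschitz, and $\rho(x)\geq|x|/(C+1)$. Its Hessian is a positive semidefinite matrix of measures. Their mass on a bounded set is controlled by that of the Laplacian of $\rho$, which is $O(1)$ by integration by parts. So $\nabla\rho$ is bounded and locally of bounded variation, uniformly in $K$ and $z$.

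A bounded, compactly supported function $u$ of bounded variation satisfies $\|u(\cdot+y)-u\|_2^2\ll|y|$, and so lies in $H^\sigma$ for all $\sigma<\frac12$. It follows that $\rho^{1-n}$, multiplied by a smooth radial cutoff to an annulus, is bounded in $H^{1+\sigma}(\R^n)$. By homogeneity, $\rho^{1-n}$ is bounded in $H^{1+\sigma}(S^{n-1})$. Now
$$A_K(\omega,z\cdot\omega)=\frac1{n-1}\int_{S^{n-1}\cap\omega^\perp}\rho^{1-n}.$$
The spherical Radon transform acts on spherical harmonics of degree $\ell$ by a scalar of size $O((1+\ell)^{-(n-2)/2})$, see \cite[Section 3.4]{Groemer}. Since $\frac32+\frac{n-2}2=\frac{n+1}2$, we conclude that
\begin{equation}\label{e:pencil}
\|\omega\mapsto A_K(\omega,z\cdot\omega)\|_{H^s(S^{n-1})}\ll1\qquad\text{for }|z|\leq\tfrac12.
\end{equation}

We now vary $z$ to obtain regularity in $\tau$. After covering the sphere by finitely many caps and rotating, it suffices to treat $\omega=(a,1)/\langle a\rangle$, where $a\in\R^{n-1}$, $|a|\leq\frac1{20}$ and $\langle a\rangle=(1+|a|^2)^{1/2}$. Let $\varphi$ be smooth, equal to one for such $a$, and supported in $|a|\leq\frac1{10}$. Put
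$$G(a,b)=\varphi(a)\,\psi\big(b/\langle a\rangle\big)\,A_K\big((a,1)/\langle a\rangle,\,b/\langle a\rangle\big).$$
Let $y$ be either $0$ or $(\frac1{10},0,\ldots,0)\in\R^{n-1}$. The function $a\mapsto G(a,a\cdot y+c)$ vanishes unless $|c|\leq\frac13$. For such $c$ it is bounded in $H^s(\R^{n-1})$, by \eqref{e:pencil} with $z=(y,c)$. Integrating over $c$ and using Plancherel's theorem gives
$$\iint(1+|\alpha+\beta y|)^{2s}|\hat G(\alpha,\beta)|^2d\alpha\,d\beta\ll1.$$
Adding these bounds for the two values of $y$, we get $\iint(1+|\beta|)^{2s}|\hat G|^2\ll1$. Equivalently, $\int\|G(a,\cdot)\|_{H^s}^2da\ll1$. The substitution $b=\langle a\rangle\tau$ completes the proof.
\end{proof}

\subsection{Sections at a given depth}
For $z$ in the interior of $B$, let $W(z)=(B-z)\cap(z-B)$, so that $z+W(z)$ is the Macbeath region of $z$. For $0<\kappa<1$ and $z'\in z+\kappa W(z)$ we have
\begin{equation}\label{e:Macbeath}
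(1-\kappa)W(z)\subseteq W(z')\subseteq(1+\kappa)W(z).
\end{equation}
The first inclusion follows from the convexity of $W(z)$. For the second, write $z'=z+\kappa y_0$. If $y\in W(z')$, then $z\pm y/(1+\kappa)$ is a convex combination of the points $z'\pm y$ and $z-y_0$ of $B$.

Define the depth $u$ of $(\omega,\tau)$ to be the distance from $\tau$ to the nearer endpoint of the interval $\{x\cdot\omega:x\in B\}$. Suppose that $\tau$ is interior to this interval. Let $z$ be the centroid of the section $S=B\cap\{x\cdot\omega=\tau\}$, and let $\Sigma=B\cap\{|x\cdot\omega-\tau|\leq u\}$. Then
\begin{equation}\label{e:cap}
z+W(z)\subseteq\Sigma\subseteq z+(2n+2)W(z).
\end{equation}
The first inclusion holds because $W(z)$ is symmetric and one side of the slab supports $B$. For the second, translate so that $z=0$. Both sides of the slab meet $B$. Given $x\in\Sigma$, we can therefore find $b\in B$ and $\theta\in[\frac12,1]$ with $y=\theta x+(1-\theta)b\in S$. A convex body of dimension $n-1$ with centroid $0$ satisfies $-S\subseteq(n-1)S$. Hence $-\theta x=(1-\theta)b-y\in(n+1)B$, and so $\pm x\in(2n+2)B$.

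Let $\Delta_\eta$ denote the $n$-th forward difference in $\tau$, with step $\eta$. Let $\mathcal H_\delta$ be the set of $(\omega,\tau)$ for which $\tau$ is interior and the depth lies in $[\delta,2\delta]$.

\begin{Lem}\label{l:depth}
There is a constant $C_1=C_1(n)\geq n$ such that, whenever $\delta\geq C_1\eta>0$,
$$\iint_{\mathcal H_\delta}|\Delta_\eta A_B|^2d\omega\,d\tau\ll_{B,s}\delta^n(\eta/\delta)^{2s}.$$
\end{Lem}
\begin{proof}
Let $\kappa=1/(30\sqrt n)$. Among the centroids of the sections in $\mathcal H_\delta$, choose a maximal family $\{z_i\}$ for which the sets $z_i+\kappa W(z_i)$ are disjoint. By \eqref{e:cap}, these sets lie within distance $4\delta$ of $\partial B$. By John's theorem there are matrices $L_i$ with $L_i\D\subseteq W(z_i)\subseteq\sqrt nL_i\D$. Comparing volumes gives
\begin{equation}\label{e:volumes}
\sum_i|\det L_i|\ll_B\delta.
\end{equation}

Fix $i$, and write $L=L_i$, $C=(4n+5)\sqrt n$ and $K=L^{-1}(B-z_i)\cap C\D$. Consider those $(\omega,\tau)\in\mathcal H_\delta$ whose centroid $z$ is such that $z+\kappa W(z)$ meets $z_i+\kappa W(z_i)$. By maximality, these sets of pairs cover $\mathcal H_\delta$ as $i$ varies. For such a pair, \eqref{e:Macbeath} gives
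$$\tfrac12W(z_i)\subseteq W(z)\subseteq2W(z_i),\qquad z-z_i\in3\kappa W(z_i)\subseteq\tfrac1{10}L\D.$$
It follows from \eqref{e:cap} that $\Sigma\subseteq z_i+CL\D$, and that $w=|L^t\omega|$ satisfies $w\asymp_n\delta$.

Put $\omega'=L^t\omega/w$ and $\tau'=(\tau-z_i\cdot\omega)/w$, so that $|\tau'|\leq\frac1{10}$. If $C_1$ is large enough, then $n\eta\leq\delta$ and $n\eta/w\leq\frac1{10}$. All the sections occurring in $\Delta_\eta A_B(\omega,\tau)$ then lie in $\Sigma$, and
$$\Delta_\eta A_B(\omega,\tau)=|\det L|\,w^{-1}\Delta_{\eta/w}(\psi A_K)(\omega',\tau').$$
The Jacobian of $\omega\mapsto\omega'$ is $|\det L|w^{-n}$, so $d\omega\,d\tau=w^{n+1}|\det L|^{-1}d\omega'd\tau'$. Also $\|\Delta_hg\|_2\ll h^s\|g\|_{H^s}$ for all $h>0$, because $s\leq n$. By Lemma \ref{l:local}, the pairs attached to $i$ therefore contribute
$$\ll|\det L_i|\,\delta^{n-1}(\eta/\delta)^{2s}.$$
Summing over $i$ with \eqref{e:volumes} proves the lemma.
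\end{proof}

\subsection{Proof of Proposition \ref{p:maximal}}
Take $\eta=1/(4R)$. The Fourier transform of $\Delta_\eta A_B(\omega,\cdot)$ is $(e(r\eta)-1)^n\hat\chi_B(r\omega)$, and $|e(r\eta)-1|\geq1$ for $R\leq r\leq2R$. Since $\Delta_\eta A_B$ has uniformly bounded support, it follows that
\begin{equation}\label{e:L1}
\cM_R(\omega)\ll\int_\R|\Delta_\eta A_B(\omega,\tau)|d\tau.
\end{equation}

We split this integral according to depth. By Cauchy--Schwarz and Lemma \ref{l:depth}, the part coming from $\mathcal H_\delta$ has $L^2(S^{n-1})$-norm $O(\delta^{(n+1)/2-s}\eta^s)$. The sum over $\delta=2^kC_1\eta\leq\operatorname{diam}B$, $k\geq0$, is $O(\eta^s)$.

In what remains, the integrand vanishes unless $\tau$ is within $C_1\eta$ of an endpoint. Here we use Plancherel's theorem and polar coordinates to get
\begin{align*}
\iint|\Delta_\eta A_B|^2d\omega\,d\tau&\ll\int_{\R^n}\min(1,\eta|\xi|)^{2n}|\hat\chi_B(\xi)|^2|\xi|^{1-n}d\xi\\
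&\leq\eta^{n-1}\int_{\R^n}\min(1,\eta|\xi|)^2|\hat\chi_B(\xi)|^2d\xi\\
&\ll\eta^{n-1}\sup_{|y|\leq\eta}\|\chi_B(\cdot+y)-\chi_B\|_2^2\ll\eta^n.
\end{align*}
By Cauchy--Schwarz, this part of \eqref{e:L1} has norm $O(\eta^{(n+1)/2})$. \qed

\section{Applications to counting}
\subsection{Moments of the discrepancy}
\begin{proof}[Proof of Corollary \ref{c:Borel}]
We have $\vol(B)D(\Lambda,B)=|E_{\chi_B}(\Lambda)|$. Since $\vol(B)\geq1$, we also have $\|\chi_B\|_p\leq\|\chi_B\|_2=\vol(B)^{1/2}$. Both assertions now follow from Theorem \ref{t:moments}.
\end{proof}

\subsection{Exceptional dual vectors}
For the rest of the paper fix $B$, $x_0$ and a small $\epsilon>0$. Constants may depend on all three. Let $\chi_t$ be the indicator function of $tB+x_0$. Let $T\geq2$ be a power of two, and put
$$Y=T^{(n-1)/2+\epsilon},\qquad m_T(\xi)=T^n\cM_{T|\xi|}(\xi/|\xi|)\quad\text{for }|\xi|\geq1/T.$$
We have $\hat\chi_t(\xi)=e(-x_0\cdot\xi)t^n\hat\chi_B(t\xi)$. Hence, for $T\leq t\leq2T$ and $|\xi|\geq1/T$,
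\begin{equation}\label{e:dominate}
|\hat\chi_t(\xi)|\ll m_T(\xi),\qquad|\partial_t\hat\chi_t(\xi)|\ll|\xi|m_T(\xi).
\end{equation}
Call a lattice $\Lambda$ \emph{good at scale $T$} if every nonzero $\xi\in\Lambda^*$ satisfies
\begin{equation}\label{e:good}
|\xi|\geq1/T\qquad\text{and}\qquad\min(|\xi|,T^n)^{1/2}m_T(\xi)\leq Y.
\end{equation}

\begin{Lem}\label{l:good}
Almost every $\Lambda\in X_n$ is good at all sufficiently large scales $T=2^k$.
\end{Lem}
\begin{proof}
Let $\epsilon'=\epsilon/(n+1)$, and apply Proposition \ref{p:maximal} with $2s=n+1-\epsilon'$. By Chebyshev's inequality, the set of $\xi\in\R^n$ violating \eqref{e:good} has volume
$$\ll T^{-n}+\frac{T^{n-1}}{Y^2}\int_{1/T}^\infty\min(r,T^n)(Tr)^{\epsilon'}\frac{dr}{r^2}\ll T^{-\epsilon}.$$
By Siegel's theorem, $\Lambda^*\setminus\{0\}$ meets this set with probability $O(T^{-\epsilon})$. These probabilities are summable over $T=2^k$, so the Borel--Cantelli lemma applies.
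\end{proof}

\subsection{Dilations}
\begin{proof}[Proof of Theorem \ref{t:convex}]
Let $p=p_n\geq4$, and define $J$ by $2^J=T^{n-1}$. Fix a Schwartz function $\phi$ such that $\hat\phi(0)=1$ and $\hat\phi$ is supported in $\D$. Consider the functions
\begin{align*}
f_{0,t}&=\chi_t-\chi_t*\phi&&\text{for }t\in\Z\cap[T,2T],\\
f_{j,t}&=\chi_t-\chi_{t-2^{-j}}&&\text{for }t\in2^{-j}\Z\cap(T,2T],\quad1\leq j\leq J.
\end{align*}

If $t,t'\in[T,2T]$ and $|t-t'|\leq h\leq1$, then $\chi_t-\chi_{t'}$ is supported within distance $O(h)$ of the boundary of $tB+x_0$. This neighborhood has volume $O(T^{n-1}h)$. We also have $\|\chi_t(\cdot+y)-\chi_t\|_2^2\ll T^{n-1}|y|$ for all $y$. These facts and \eqref{e:dominate} show that, for $0\leq j\leq J$ and $|\xi|\geq1/T$,
$$\|f_{j,t}\|_2\ll2^{-j/2}Y,\qquad\|f_{j,t}\|_\infty\ll1\leq2^{-j/2}Y,$$
$$|\hat f_{j,t}(\xi)|\ll\min(1,2^{-j}|\xi|)\,m_T(\xi)\leq2^{-j/2}\min(|\xi|,T^n)^{1/2}m_T(\xi).$$

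Apply Theorem \ref{t:structure} to $f_{j,t}$ with $\lambda=C_22^{-j/2}Y$, where $C_2$ is a large constant. The first sum in that theorem is empty. If $\Lambda$ is good at scale $T$, then the second sum is empty as well. So there are functions $\cE_{j,t}$ on $X_n$ with
$$\|\cE_{j,t}\|_p\ll2^{-j/2}Y,\qquad E_{f_{j,t}}(\Lambda)=\cE_{j,t}(\Lambda)\quad\text{for a.e. good }\Lambda.$$

For $t\in2^{-J}\Z\cap[T,2T]$, let $g_t$ be the indicator function of the boundary neighborhood above, with $h=2^{-J}$. Its support has volume $O(1)$, so $\|F_{g_t}\|_p\ll1$ by Proposition \ref{p:positive}. Set
$$Z_T=\sum_{j=0}^J\max_t|\cE_{j,t}|+\max_tF_{g_t}.$$
There are $O(2^jT)$ values of $t$ at level $j$. Bounding each maximum by the corresponding $\ell^p$-sum, and using $p\geq4$, we find that
$$\|Z_T\|_p\ll\sum_{j=0}^J(2^jT)^{1/p}2^{-j/2}Y+T^{n/p}\ll T^{1/p}Y.$$
By Markov's inequality, the Borel--Cantelli lemma and Lemma \ref{l:good}, almost every $\Lambda$ has the following property. For all large $T=2^k$, it is good at scale $T$ and $Z_T(\Lambda)\leq T^{1/p+\epsilon}Y$.

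Fix such $\Lambda$ and $T$, and let $t\in[T,2T]$ be arbitrary. Put $t_j=2^{-j}\lfloor2^jt\rfloor$, so that $t_j-t_{j-1}\in\{0,2^{-j}\}$. Then
$$\chi_t=\chi_{t_0}*\phi+f_{0,t_0}+\sum_{\substack{1\leq j\leq J\\t_j\neq t_{j-1}}}f_{j,t_j}+(\chi_t-\chi_{t_J}),$$
and the last term is at most $g_{t_J}$ in absolute value. Hence
$$|E_{\chi_t}(\Lambda)|\leq|E_{\chi_{t_0}*\phi}(\Lambda)|+Z_T(\Lambda)+O(1).$$
The function $\chi_{t_0}*\phi$ is Schwartz, so Poisson summation gives
$$E_{\chi_{t_0}*\phi}(\Lambda)=\sum_{\xi\in\Lambda^*,\ 0<|\xi|\leq1}\hat\chi_{t_0}(\xi)\hat\phi(\xi)+O(1).$$
The sum runs over a fixed finite set, and each term is $O_\Lambda(Y)$ by \eqref{e:dominate} and \eqref{e:good}. We conclude that
$$|E_{\chi_t}(\Lambda)|\ll_\Lambda t^\theta,\qquad\theta=\frac{n-1}2+\frac1p+2\epsilon.$$
After enlarging the constant, this holds for all $t\geq1$. The origin changes the count by at most one. Letting $\epsilon$ tend to zero along a sequence proves the first assertion.

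Finally let $x_0=0$. For small $t$ we have $F_{\chi_t}(\Lambda)=0$, and $\theta<n$, so the bound $|E_{\chi_t}(\Lambda)|\ll_\Lambda t^\theta$ holds for every $t>0$. Since $\theta>1$, the number of primitive vectors in $tB$ is
\[\sum_{k\geq1}\mu(k)F_{\chi_{t/k}}(\Lambda)=\frac{t^n\vol(B)}{\zeta(n)}+O_\Lambda(t^\theta).\qedhere\]
\end{proof}

\end{document}
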